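\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Mc}{\mathcal M}
\newcommand{\bb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\CAP}{Cap}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Mutually avoiding Brownian paths, conformal capacity,\\
and the growth of 3D intersection exponents}
\author{Claude}
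\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $p$ independent Brownian motions cross a condenser in $\R^3$ without meeting one another with probability $\exp(-(\kappa+o(1))\,p^{3/2}\CAP^{-1/2})$ as $p\to\infty$. Here $\CAP$ is the conformal capacity and $\kappa$ is a universal constant. The conditioned paths exit according to the flux of the $3$-harmonic potential, and their endpoints obey a large deviation principle with an explicit rate function. As an application, the intersection exponent of $p$ paths in a cone of solid angle $|\Omega|$ is asymptotic to $\kappa\,p^{3/2}|\Omega|^{-1/2}$.

\bigskip
\textit{Key words and phrases: Brownian motion, intersection exponent, conformal capacity, $3$-Laplacian, large deviations.}
\end{abstract}

\tableofcontents

\section{Introduction}
In this paper we show that the probability that many Brownian motions cross a domain of $\R^3$ without meeting is determined, to leading exponential order, by one conformal invariant of the domain. In the plane such probabilities are governed by extremal length, and the computation of the intersection exponents starts from this fact \cite{LW99,LSW1,LSW2}. In space the only conformal maps are M\"obius transformations, and to our knowledge no statement of this kind had been proved.

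Gao, Li, Li, Liu and Liu \cite{GLLLL} showed that a boundary Harnack principle can replace conformal invariance in proving that the 3D exponents are analytic. Their work leaves open the size of the exponents and their dependence on the geometry. We address these questions when the number of paths is large. In that regime the missing tool returns in nonlinear form. The Laplacian gives way to the $3$-Laplacian, extremal length gives way to conformal capacity, and all geometries share one constant.

The result on exponents is stated in Section~\ref{ss:exp}, the formula for general domains in Section~\ref{ss:cap}, and the large deviation principle (LDP) in Section~\ref{ss:ldp}. Sections~\ref{ss:outline} and~\ref{ss:org} describe the method and the layout.

\subsection{Intersection exponents of many paths}\label{ss:exp}
Let $W_1,\dots,W_p$ be independent Brownian motions in $\R^3$, with law $\Pb_{\vec x}$ when started from $\vec x=(x_1,\dots,x_p)$. Let $\tau^i_n$ be the first time at which $|W_i|=e^n$. Let $\Omega$ be a nonempty open subset of the unit sphere whose boundary has zero area. Write $|\Omega|$ for its area and $\mathsf C_\Omega:=\{x\ne0:x/|x|\in\Omega\}$. Set
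\[
Q_n:=\sup_{\vec x\in\Omega^p}\Pb_{\vec x}\big(W_1[0,\tau^1_n],\dots,W_p[0,\tau^p_n]\text{ are pairwise disjoint subsets of }\mathsf C_\Omega\big).
\]
The strong Markov property and scaling give $Q_{n+m}\le Q_nQ_m$, so we may define
\begin{equation}\label{eq:xi}
\xi_\Omega(p):=-\lim_{n\to\infty}\frac{\log Q_n}{n}=\sup_{n\ge1}\frac{-\log Q_n}{n}.
\end{equation}
For the whole sphere we write $\xi(p)$. This is the exponent usually denoted by $\xi_3(1,\dots,1)$.

The planar analogues are $(4p^2-1)/12$ in the whole plane and $p(2p+1)/3$ in a half-plane. They were predicted by Duplantier and Kwon \cite{DK} and proved by Lawler, Schramm and Werner \cite{LSW1,LSW2}. In space, the rigorous work concerns mainly two groups of paths. It is known that $\xi_3(1,2)=1$ \cite{L89}, and that $\xi_3(k,\lambda)$ is strictly concave \cite{L98} and analytic \cite{GLLLL} in $\lambda$. Moreover $1/2<\xi(2)<0.9999$ \cite{L98,Liu}. For more groups there are a formal expansion in dimension $4-\eps$ \cite{Dup} and simulations up to $p=8$ \cite{SLLLD}.

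\begin{theorem}[Growth of the exponents]\label{thm:exp}
There is a constant $\kappa\in(0,\infty)$ such that, for every $\Omega$ as above,
\[
\lim_{p\to\infty}\frac{\xi_\Omega(p)}{p^{3/2}}=\frac{\kappa}{\sqrt{|\Omega|}}.
\]
\end{theorem}

Thus the shape of the cone disappears in the limit. For example, the half-space exponent divided by $\xi(p)$ tends to $\sqrt2$.

\begin{remark}
The constant $\kappa$ is given by the variational formula \eqref{eq:kappa}. We do not find its value, nor that of $\xi(p)$ for any fixed $p\ge2$. With the estimates of \cite[Table III]{SLLLD}, the ratio $(\xi(p)+p/2)/p^{3/2}$ lies between $0.55$ and $0.58$ for all $2\le p\le8$. This suggests that $\kappa\approx2$.
\end{remark}

\subsection{Conformal capacity}\label{ss:cap}
By a \emph{condenser} we mean a bounded Lipschitz domain $D\subset\R^3$ together with nonempty open sets $A^+,A^-\subset D$ that have disjoint closures. We require that, for some $c>0$, the set $A^\pm\cap B(x,s)$ has volume at least $cs^3$ whenever $x\in A^\pm$ and $s\le1$. The \emph{conformal capacity} is
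\begin{equation}\label{eq:cap}
\CAP:=\min\Big\{\int_D|\nabla u|^3:\ u\in W^{1,3}(D),\ u=1\text{ on }A^+,\ u=0\text{ on }A^-\Big\}\in(0,\infty).
\end{equation}
The unique minimizer $u_*$ solves $\dv(|\nabla u|\nabla u)=0$ between the plates $A^\pm$. This capacity goes back to Loewner \cite{Loe}, and Gehring \cite{Geh} identified it, for rings, with the modulus of the family of crossing curves. It is M\"obius invariant, and a $K$-quasiconformal map changes it by a factor of at most $K$.

Start the $W_i$ at independent uniform points of $A^+$, and let $\tau^i$ be the hitting time of $\ol{A^-}$ by $W_i$. Let $E_p$ be the event that the sets $W_i[0,\tau^i]$, $1\le i\le p$, are pairwise disjoint and contained in $D$.

\begin{theorem}[Capacity formula]\label{thm:cap}
With $\kappa$ as in Theorem~\ref{thm:exp}, the following hold for every condenser.
\begin{enumerate}[label=\textnormal{(\roman*)}]
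\item $\displaystyle\lim_{p\to\infty}p^{-3/2}\log\Pb(E_p)=-\kappa\,\CAP^{-1/2}$.
\item For every $\phi\in C^1(\R^3)$, in probability under $\Pb(\,\cdot\mid E_p)$,
\begin{equation}\label{eq:flux}
\frac1p\sum_{i=1}^p\big(\phi(W_i(0))-\phi(W_i(\tau^i))\big)\longrightarrow\frac1{\CAP}\int_D|\nabla u_*|\,\nabla u_*\cdot\nabla\phi .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Since the plates have disjoint closures, \eqref{eq:flux} identifies the limits of the empirical laws of both endpoints. On a smooth plate the limiting density is proportional to $|\nabla u_*|^2$. So mutual avoidance replaces harmonic measure by its conformally invariant nonlinear analogue.
\end{remark}

\subsection{Large deviation principle}\label{ss:ldp}
The estimates behind these theorems give the cost of an arbitrary displacement. Let $D$ be a bounded Lipschitz domain. Start the $W_i$ at independent uniform points of $D$, and stop them at independent exponential times $\zeta_i$ of rate one. Let $G_p$ be the event that the stopped paths are pairwise disjoint and contained in $D$, and put
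\[
\sigma_p:=\frac1p\sum_{i=1}^p\big(\delta_{W_i(0)}-\delta_{W_i(\zeta_i)}\big).
\]
Let $\Mc$ be the set of signed measures on $\ol D$ with total mass zero and total variation at most two. It is compact in the weak topology. For $\sigma\in\Mc$ define
\begin{equation}\label{eq:I}
I(\sigma):=\inf\Big\{\int_D|j|^{3/2}:\ j\in L^{3/2}(D;\R^3),\ \dv j=\sigma\Big\},
\end{equation}
where $j$ is extended by zero and the divergence is a distribution on $\R^3$. This is a transport problem of the type introduced by Beckmann \cite{Bec}.

\begin{theorem}[LDP]\label{thm:ldp}
For every open $\mathcal O\subset\Mc$ and every closed $\mathcal C\subset\Mc$,
\begin{align*}
\liminf_{p\to\infty}p^{-3/2}\log\Pb(G_p,\ \sigma_p\in\mathcal O)&\ge-\kappa\inf_{\mathcal O}I,\\
\limsup_{p\to\infty}p^{-3/2}\log\Pb(G_p,\ \sigma_p\in\mathcal C)&\le-\kappa\inf_{\mathcal C}I.
\end{align*}
\end{theorem}

Since $I(0)=0$, the same bounds hold under $\Pb(\,\cdot\mid G_p)$.

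The power $3/2$ is familiar in physics. For star polymers with many self-avoiding arms it follows from the scaling arguments of Daoud and Cotton \cite{DC} and Witten and Pincus \cite{WP}. Hellerman, Orlando, Reffert and Watanabe \cite{HORW} argued that operators of large charge $p$ in a three-dimensional conformal field theory have dimension of order $p^{3/2}$, and are described by an effective action that is cubic in the gradient of a scalar field; see also \cite{MPRS}. Those arguments are not rigorous. The functional \eqref{eq:I} is the convex dual of the cubic action, so our theorems establish the leading order of this picture for mutually avoiding Brownian paths.

\subsection{Outline of the proof}\label{ss:outline}
A \emph{block} consists of $N$ disjoint paths crossing a rectangular box, each of which begins and ends in a small ball that the others avoid. We define $\kappa$ as the least cost of a block, normalized by $N^{3/2}$ and by the shape of the box.

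For the lower bounds on probabilities, we follow a nearly optimal block by its mirror image. Each path then returns to its original position in the cross-section, so the pair can be repeated to form a cable. Reflection is used here in the spirit of Hammersley and Welsh \cite{HW}. We fill space with rescaled cables pointing along a given flow $j$. In three dimensions the cables can be reconnected, at negligible cost, where the flow changes direction. The total cost is $\kappa p^{3/2}\int|j|^{3/2}$.

For the upper bounds, we must extract a block from an arbitrary family of disjoint crossings of a box. This calls for separation of the endpoints. The separation lemmas of \cite{L98,GLLLL} concern a fixed number of paths, whereas here the exceptional probability must be much smaller than $e^{-p^{3/2}}$. As in \cite{GLLLL}, we freeze all paths but one and use the thinness of their sausage. We ask only for polynomial separation, at some height near each end of the box, and we obtain it outside an event of probability $e^{-cp^2}$. This gives a sharp bound for the crossings of any finite family of disjoint boxes.

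Finally, we tile the layers between the level sets of a test function $u$ by thin boxes. H\"older's inequality then produces $\int|\nabla u|^3$, as in the classical length--area method. A crude first use of the box estimate shows that few crossings of a layer touch the sides of the boxes.

\subsection{Organization of the paper}\label{ss:org}
Section~\ref{sec:not} fixes notation and records elementary facts. Section~\ref{sec:blocks} defines blocks and $\kappa$. Section~\ref{sec:low} contains the constructions and the proof that $\kappa>0$, and Section~\ref{sec:up} contains the upper bounds. The three theorems are proved in Section~\ref{sec:proofs}. An analytic approximation lemma is proved in Appendix~\ref{app}.

\section{Notation and preliminary results}\label{sec:not}

\subsection{Notation}
\paragraph{Sets.} We write $B(x,r)$ for the open ball, $F^{(r)}$ for the open $r$-neighborhood of $F$, and $|F|$ for volume, or length if $F$ is a curve. Put $\En_F(u):=\int_F|\nabla u|^3$.

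\paragraph{Boxes.} A \emph{box} $R$ is an isometric image of $(0,\ell)^2\times(0,h)$. The third coordinate is the \emph{height}. The closed faces at heights $0$ and $h$ are the \emph{bottom} and the \emph{top}, and the other four are the \emph{sides}. The \emph{column} of $R$ is the image of $(0,\ell)^2\times\R$. We set $\alpha(R):=h/\ell$. A curve $\gamma$ \emph{crosses} $R$ during $[s,t]$ if $\gamma(s)$ is in the bottom, $\gamma(t)$ is in the top, and $\gamma(s,t)\subset R$.

\paragraph{Constants.} Positive constants $c,C$, and those implicit in $O(\cdot)$, may depend on data already fixed. They never depend on $p$ or on starting points.

\subsection{Connectors}
A \emph{$\lambda$-path} is a Brownian motion stopped at an independent exponential time of rate $\lambda$. If its starting point is given Lebesgue measure, the resulting measure on paths is invariant under time reversal and isometries. For an open set $V$ with Dirichlet heat kernel $p^V_t$, the function $g^\lambda_V(x,y):=\int_0^\infty\lambda e^{-\lambda t}p_t^V(x,y)\,dt$ is the density of the endpoint of a $\lambda$-path from $x$, on the event that it stays in $V$.

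A \emph{connector} $(V,B,B',\lambda)$ consists of an open set $V$, a source ball $B\subset V$, a target ball $B'\subset V$ and a rate $\lambda$. Its \emph{weight} is
\[
w:=|B'|\inf_{x\in B,\,y\in B'}g^\lambda_V(x,y)\in[0,1].
\]
Weights are invariant under Brownian scaling. Hence all \emph{short connectors}
\[
\big(B(x,2r),B(x,r),B(x,r),r^{-2}\big)
\]
have the same positive weight, which we denote by $e^{-C_0}$.

\begin{lemma}\label{lem:conn}
Given $0<\rho\le r_0$, there is $C$ such that for every polygonal curve $\Gamma$ from $x$ to $x'$ and all $r,r'\in[\rho/2,r_0]$, the connector
\[
\big(B(x,2r)\cup\Gamma^{(\rho)}\cup B(x',2r'),\ B(x,r),\ B(x',r'),\ 1\big)
\]
has weight at least $e^{-C(1+|\Gamma|)}$.
\end{lemma}
\begin{proof}
Take points $x=y_0,\dots,y_n=x'$ on $\Gamma$ with $|y_k-y_{k+1}|\le\rho/4$ and $n\le C(1+|\Gamma|)$. For $t\in[1,2]$, the heat kernel of $B(y_k,\rho)$ is at least $c$ on $B(y_k,\rho/4)\times B(y_{k+1},\rho/4)$. The heat kernels of $B(x,2r)$ and $B(x',2r')$ are likewise bounded below on $B(x,r)^2$ and $B(x',r')^2$. By Chapman--Kolmogorov, $p^V_t\ge c^{n+2}$ on $B(x,r)\times B(x',r')$ for $t\in[n+2,n+3]$. Integrate over these $t$.
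\end{proof}

\subsection{Flows and potentials}
By H\"older's inequality and the Hahn--Banach theorem,
\begin{equation}\label{eq:dual}
I(\sigma)^{2/3}=\sup\Big\{\int u\,d\sigma:\ u\in C^1(\R^3),\ \En_D(u)\le1\Big\}.
\end{equation}
A \emph{polyhedral flow} is a vector field $j$ that equals a constant $j_T$ on each tetrahedron $T$ of a finite simplicial complex and vanishes elsewhere. Its divergence is a signed measure on the faces. On the face between $T$ and $T'$, with unit normal $\mathbf n$ pointing into $T'$, its density is $(j_{T'}-j_T)\cdot\mathbf n$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:approx}
\textnormal{(i)} If $\sigma\in\Mc$ and $I(\sigma)<\infty$, there are polyhedral flows $j_n$ with compact support in $D$ such that $\dv j_n\to\sigma$ in $\Mc$ and $\int|j_n|^{3/2}\to I(\sigma)$.

\textnormal{(ii)} For every condenser and $\eps>0$, there is a polyhedral flow $j$ with compact support in $D$ such that $\dv j$ has compact support in $A^+\cup A^-$, $(\dv j)(A^+)=1$, and $\int|j|^{3/2}\le\CAP^{-1/2}+\eps$.

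\textnormal{(iii)} For every condenser there are $u_n\in C^\infty(\R^3)$ such that $\nabla u_n\to\nabla u_*$ in $L^3(D)$, $u_n\to1$ uniformly on $\ol{A^+}$, and $u_n\to0$ uniformly on $\ol{A^-}$.
\end{lemma}

\section{Blocks and cables}\label{sec:blocks}
In this section we define $\kappa$ and explain how blocks are joined.

\subsection{The constant}
\begin{definition}[Block]\label{def:block}
A \emph{block} $\bb$ consists of a box $R$ of height $h$, an integer $N\ge1$, a radius $0<r<h/4$, a rate $\lambda>0$, points $a_1,\dots,a_N$ in the bottom of $R$, and points $b_1,\dots,b_N$ in its top. The $2N$ closed balls of radius $2r$ about these points must be disjoint and lie in the column of $R$. Put
\[
U_i:=\big(R\cup B(a_i,2r)\cup B(b_i,2r)\big)\setminus\bigcup_{l\ne i}\big(B(a_l,2r)\cup B(b_l,2r)\big).
\]
We say that $N$ curves \emph{realize} $\bb$ if they are pairwise disjoint and the $i$-th one runs inside $U_i$ from the \emph{entrance ball} $B(a_i,r)$ to the \emph{exit ball} $B(b_i,r)$. Let $q(\bb)$ be the probability that independent $\lambda$-paths, started uniformly in the entrance balls, realize $\bb$.
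\end{definition}

Define
\begin{equation}\label{eq:kappa}
\kappa(\bb):=\frac{-\log q(\bb)+C_0N}{\alpha(R)\,N^{3/2}},\qquad \kappa:=\inf_{\bb}\kappa(\bb).
\end{equation}
The number $\kappa(\bb)$ is invariant under isometries and Brownian scaling. Clearly $\kappa\ge0$, and blocks with $N=1$ show that $\kappa<\infty$.

\subsection{Gluing}
A \emph{slot} is a pair $(\bb,i)$ with $1\le i\le N$. A \emph{chain} is a finite alternating sequence of connectors and slots that begins and ends with a connector. The entrance ball of each slot must be the target of the preceding connector, and its exit ball must be the source of the next one.

Consider finitely many blocks and chains, with each slot used at most once. For each chain, start an independent Brownian motion anywhere in its first source ball. Cut it into consecutive pieces, one for each term of the chain, by independent exponential durations with the corresponding rates. We say that the system \emph{succeeds} if each connector piece stays in its set $V$ and ends in its target, and the pieces in each block satisfy the requirements of Definition~\ref{def:block}.

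\begin{lemma}\label{lem:glue}
The system succeeds with probability at least $\prod w\cdot\prod q(\bb)$, where the products run over all connectors and all blocks.
\end{lemma}
\begin{proof}
By the Markov property, the probability is an integral over the positions at the cutting times. It has a factor $g^\lambda_V$ for each connector. For each block it has the joint law of the pieces in its used slots, restricted to the required event. Replace each $g_V^\lambda$ by its lower bound $w/|B'|$. The slot pieces then become independent, with uniform starting points, and the integral factorizes. A block contributes at least $q(\bb)$, since leaving slots unused only removes constraints.
\end{proof}

\subsection{Cables}\label{ss:cables}
Let $\bb$ have box $(0,\ell)^2\times(0,h)$. Its \emph{mirror} $\bb^*$ has box $(0,\ell)^2\times(h,2h)$, entrance points $b_i$, exit points $a_i+(0,0,2h)$, and the same $r$ and $\lambda$. Reflection in the plane at height $h$, followed by time reversal, shows that $q(\bb^*)=q(\bb)$. We call $(\bb,\bb^*)$ a \emph{double block}.

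A \emph{cable} is a finite stack of consecutive vertical translates of a double block. The $i$-th slots of consecutive blocks are joined by short connectors, and together they form the $i$-th \emph{wire}. This wire enters and leaves the cable on the vertical line through $a_i$, called its \emph{axis}. The axes are more than $4r$ apart, and more than $2r$ from the boundary of the column. The following facts are immediate from Definition~\ref{def:block} and $h>4r$.
\begin{enumerate}[label=(C\arabic*)]
\item On success, the paths in different wires are disjoint. They lie in the column and within distance $2r$ of the boxes of the cable.
\item On success, the path in one wire avoids the $2r$-neighborhood of the parts of the other axes that lie below or above the cable.
\end{enumerate}
Since $\alpha(R)N^{3/2}=(N/\ell^2)^{3/2}|R|$, a cable whose boxes have total volume $v$ contributes to the product in Lemma~\ref{lem:glue} a factor of at least
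\begin{equation}\label{eq:cable}
\exp\big(-\kappa(\bb)\,(N/\ell^2)^{3/2}\,v\big).
\end{equation}

\section{Lower bounds on the non-intersection probability}\label{sec:low}
In Section~\ref{ss:poly} we lay cables along a polyhedral flow. Section~\ref{ss:pos} deduces that $\kappa>0$, and Section~\ref{ss:cone} treats cones.

\subsection{Paths along a polyhedral flow}\label{ss:poly}
\begin{proposition}\label{prop:low}
Let $j$ be a polyhedral flow, and let $\dv j=\sigma^+-\sigma^-$ be the Jordan decomposition. Let $G$ be an open set containing the support of $j$, and let $\eps>0$. For all large $p$ there are $n=O(p)$ pairs of balls $B_i^\pm=B(x_i^\pm,cp^{-1/2})\subset G$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For every continuous $f$ with $|f|\le1$,
\[
\limsup_{p\to\infty}\Big|\frac1p\sum_{i\le n}f(x_i^\pm)-\int f\,d\sigma^\pm\Big|\le\eps .
\]
\item Independent $1$-paths started anywhere in $B_1^+,\dots,B_n^+$ are pairwise disjoint, stay in $G$ and end in $B_1^-,\dots,B_n^-$ with probability at least
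\[
\exp\Big(-(\kappa+\eps)\,p^{3/2}\int|j|^{3/2}-O(p\log p)\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a block with $\kappa(\bb)\le\kappa+\eps$. In the first three steps space is dilated by $\sqrt p$, and $T$ denotes a dilated tetrahedron. The vectors $j_T$ are unchanged.

\step{Step 1: Strands.}
For each $T$ with $j_T\ne0$, rotate $\bb$ so that height increases in the direction of $j_T$, and rescale it so that $N/\ell^2=|j_T|$. Call the resulting radius $r_T$. Tile space periodically by translates of the double block. The axes form a periodic family of parallel oriented lines, with $|j_T|$ lines per unit of orthogonal area.

Let $T^\circ$ be the open tetrahedron of points of $T$ at distance more than $1$ from $\partial T$. A \emph{strand} is the closure of a nonempty intersection of an axis with $T^\circ$. It has an initial and a terminal point on $\partial T^\circ$. There are $O(p)$ strands, and they are at distance at least $c$ from one another.

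\step{Step 2: Links and tracks.}
Let $M$ be large. Tile the plane of each face by squares $S$ of side $M$. Keep those that lie in the face at distance at least $C_1$ from its edges. We choose $C_1$, depending only on the complex, so that the prisms $S\times[-1,1]$ of different faces are at distance at least $1$, and so that their bases lie in faces of the adjacent tetrahedra $T^\circ$.

Consider one prism, between $T$ and $T'$, and put $v=j_T\cdot\mathbf n$ and $v'=j_{T'}\cdot\mathbf n$. (On an outer face one of these is zero.) On each base, consider the strand ends at distance at least $1$ from the edges of that base. By periodicity their numbers are $|v|M^2+O(M)$ and $|v'|M^2+O(M)$, with constants independent of $M$. If $vv'\le0$, we do nothing.

If $vv'>0$, then one base carries terminal points and the other carries initial points. Select equally many from the two bases, as many as possible. There is a unit vector $e$ parallel to $S$ such that $|e\cdot(x-x')|\ge c_M$ for any two selected points on the same base. Indeed, a uniformly chosen $e$ works with positive probability if $c_M$ is small. Match the points in increasing order of $e\cdot x$, and join matched points by segments, called \emph{links}.

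Two links of one prism are at least $c_M$ apart at equal heights and have slopes bounded in terms of $M$. Their distance is therefore bounded below. Links in different prisms are at distance at least $1$. A point of a link at distance $t$ from a base is at distance at least $\max\{t,c-CMt\}$ from every strand on that side, except the one to which the link is attached. It is at distance at least $1$ from the strands of all other tetrahedra.

The strands and links thus form oriented polygonal curves at mutual distances at least $2\rho$, where $\rho>0$ does not depend on $p$. We may take $\rho\le\min_T r_T$. Discard the closed curves, and call the others \emph{tracks}. In every case the prism contains $(v'-v)^+M^2+O(M)$ starting points and $(v'-v)^-M^2+O(M)$ endpoints of tracks. There are $O(p/M^2)$ prisms, and $O(M\sqrt p)$ strand ends outside them. Let $x_i^\pm$ be the starting point and the endpoint of the $i$-th track, scaled back by $p^{-1/2}$. Then (a) holds with $O(1/M)$ in place of $\eps$, and we fix $M$ accordingly.

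\step{Step 3: Inserting cables.}
In each $T$, keep the double blocks that lie in $T^\circ$ at distance more than $4r_T$ from its boundary. By convexity, those in one column are consecutive, so they form a cable. By \eqref{eq:cable}, all cables together contribute at least
\begin{equation}\label{eq:bulk}
\exp\Big(-\kappa(\bb)\,p^{3/2}\int|j|^{3/2}\Big).
\end{equation}
Turn each track into a chain as follows. Where it passes through a cable, use the corresponding wire. For each remaining portion $\Gamma$, use the connector of Lemma~\ref{lem:conn}. Its end balls have radius $r_T$ at an end attached to a cable, and radius $\rho/2$ at an end of the track. The latter balls, scaled back, are the $B_i^\pm$.

There are $O(p)$ remaining portions. They consist of links and of parts of strands within bounded distance of the faces, so their total length is $O(p)$. The product of their weights is therefore $e^{-O(p)}$. By Lemma~\ref{lem:glue}, the system succeeds with probability at least $e^{-O(p)}$ times \eqref{eq:bulk}. On success the paths are pairwise disjoint, by (C1), (C2) and the separation of tracks and of axes. They stay within bounded distance of the dilated support of $j$.

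\step{Step 4: Lifetimes.}
Return to the original scale, so that the paths lie in $G$ for large $p$. The total duration $t_i$ of the $i$-th chain is a sum of independent exponential variables with rates $\lambda_1,\lambda_2,\ldots\in[cp,Cp]$. The $t_i$ are independent of one another and of the Brownian motions. Conditioning on all summands but the first shows that the density of $t_i$ at $t$ is at most
\[
\lambda_1e^{-t}\prod_{k\ge2}\frac{\lambda_k}{\lambda_k-1}.
\]
There are $O(p^{3/2})$ summands in all. Hence the joint density of $(t_i)$ is at most $e^{O(p\log p)}$ times that of independent exponential variables of rate one. This proves (b).
\end{proof}

\subsection{Positivity of the constant}\label{ss:pos}
This is the only place where we use the fact that Brownian paths in $\R^3$ intersect.

\begin{proposition}\label{prop:pos}
$\kappa>0$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:low} to $j=(0,0,1)$ on $[0,1]^3$, with $G=(-1,2)^3$ and $\eps<1/10$. The measures $\sigma^\pm$ are the area measures of the bottom and the top of the cube. For large $p$, at least $p/2$ indices $i$ have $B_i^+$ below height $1/4$ and $B_i^-$ above height $3/4$. We bound the probability in (b) from above using these paths.

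Put $\delta=10p^{-1/2}$ and $z_k=1/4+4k\delta$. Cover $[-1,2]^2$ by at most $p/4$ squares of side $\delta$. Fix $k$ with $z_{k+1}\le3/4$, and condition on the paths up to their first visits to height $z_k$. If all the hitting points lie in $G$, we can form at least $p/8$ disjoint pairs of paths whose hitting points share a square. Continue each path until it has moved a distance $3\delta$, which happens before it reaches height $z_{k+1}$. Each pair intersects with probability at least an absolute constant $c_1>0$, independently of the other pairs (see \cite[Chapter 9]{MP}, and use scaling).

There are at least $\sqrt p/100$ such $k$. So the probability in (b) is at most $(1-c_1)^{p^{3/2}/800}$, and $\kappa+\eps\ge c_1/800$. Let $\eps\to0$.
\end{proof}

\subsection{Paths in a cone}\label{ss:cone}
\begin{proposition}\label{prop:cone}
$\limsup_{p\to\infty}p^{-3/2}\xi_\Omega(p)\le\kappa|\Omega|^{-1/2}$.
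\end{proposition}
\begin{proof}
Fix a block with $q(\bb)>0$ and column $(-\frac12,\frac12)^2\times\R$, and fix $m\ge1$. For small $\theta>0$, let $\mathcal K$ be the cable of $m$ double blocks whose bottom is at height $1/\theta$. Put $\beta=1+(2mh+1)\theta$. The bottom of the dilated cable $\beta\mathcal K$ is one unit above the top of $\mathcal K$. Join corresponding wires by straight segments, and use the connectors of Lemma~\ref{lem:conn} with $\rho=r$. For small $\theta$ they have weights at least $e^{-C}$, where $C$ depends only on $\bb$. Repeat this picture under the dilations $\beta^k$, $k\ge0$.

As $\theta\to0$, the segments become vertical and $\beta\to1$. Hence for small $\theta$, on success, the $N$ paths are disjoint and lie in the pyramid $\{|x_1|,|x_2|<\theta x_3/2\}$. Rescale so that the entrance balls of $\mathcal K$ are inside the unit ball. Then $n/\log\beta+O(1)$ cables suffice to reach radius $e^n$.

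The pyramid cuts the unit sphere in a spherical square of side $(1+o(1))\theta$. Small patches of the sphere are nearly flat, so $\mathsf C_\Omega$ contains $(1-o(1))|\Omega|\theta^{-2}$ disjoint rotated copies of the pyramid. Fix $\eps\in(0,1)$ and take $\theta^2=(1-\eps)|\Omega|N/p$. For large $p$ there is room for $\lceil p/N\rceil$ copies. We apply Lemma~\ref{lem:glue}, with short connectors at both ends of each chain, then \eqref{eq:cable} and the strong Markov property at the unit sphere. Letting $n\to\infty$ gives
\[
\xi_\Omega(p)\le\Big\lceil\frac pN\Big\rceil\frac{2mh\,\kappa(\bb)N^{3/2}+CN}{\log\beta}.
\]
Therefore
\[
\limsup_{p\to\infty}\frac{\xi_\Omega(p)}{p^{3/2}}\le\frac{2mh\,\kappa(\bb)+CN^{-1/2}}{(2mh+1)\sqrt{(1-\eps)|\Omega|}}.
\]
Let $m\to\infty$ and $\eps\to0$, and take the infimum over $\bb$.
\end{proof}

\section{Upper bounds on the non-intersection probability}\label{sec:up}
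Throughout this section $F\subset\R^3$ is a fixed compact set. A \emph{disjoint family} is a family of initial segments $W_i[0,t_i]$, $1\le i\le p$, that are pairwise disjoint and contained in $F$. The times $t_i$ may depend on all the paths. Section~\ref{ss:sep} proves a separation estimate, Section~\ref{ss:boxes} bounds crossings of boxes, and Section~\ref{ss:transport} treats general displacements.

\subsection{Finding separated levels}\label{ss:sep}
Put
\[
H=p^2,\qquad r=p^{-35},\qquad \eta=r^2p^{-3}.
\]
Let $R$ be a box of height $h$, and let $0<z^-<z^+<h$. Suppose that a path crosses $R$ during $[s,t]$. Let $t'$ be its first time after $s$ at height $z^+$, and $s'$ its last time before $t'$ at height $z^-$. We call $[s',t']$ the \emph{trimmed crossing}.

\begin{lemma}[Separation]\label{lem:sep}
Fix $R$. For large $p$, the following hold outside an event of probability $e^{-cp^2}$.
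\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $|W_i(t)-W_i(t')|<r/2$ for all $i$ and all $t,t'\le H$ with $|t-t'|\le\eta$.
\item There are $z^-\in(0,3/p)\cap r\Z$ and $z^+\in(h-3/p,h)\cap r\Z$ with the following property. For every $i$ and every crossing of $R$ by $W_i$ before time $H$, both endpoints of the trimmed crossing are at distance more than $5r$ from $\bigcup_{l\ne i}W_l[0,H]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Delta=p^{-4}$. By the Gaussian tail bound and a union bound, outside an event of probability $p^{O(1)}e^{-cp^3}$, (a) holds and no path moves a distance $\Delta$ within a time $p^{-11}$ before $H$. Call the points $W_l(k\eta)$ with $k\in\Z\cap[0,H/\eta]$ \emph{samples}. There are at most $2p^6r^{-2}$ of them.

For an offset $o\in r\Z\cap[0,\Delta)$, consider the planes at heights $o+\Delta\Z$. There are $\Delta/r$ offsets, and each sample is within $6r$ of the planes of at most $13$ of them. So for some offset at most $26p^{10}/r$ samples are within $6r$ of its planes. Call such an offset \emph{sparse}.

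Fix any offset $o$ and an index $i$. A \emph{passage} is an interval in $[0,H]$ during which $W_i$ goes from one of the planes to the next higher one, staying strictly between them at interior times. Passages have disjoint interiors and are determined by the height coordinate of $W_i$. An endpoint of a passage is \emph{bad} if $W_i$ is then within $6r$ of a sample of another path.

Condition on the other paths and on the height coordinate of $W_i$. Assume that all passages last at least $p^{-11}$, and that at most $26p^{10}/r$ samples of the other paths are within $6r$ of the planes. Both assumptions are measurable with respect to the conditioning. The starting times $s_0<s_1<\cdots$ of the passages are now deterministic. They are at least $p^{-11}$ apart, and there are at most $p^{13}$ of them. The two remaining coordinates of $W_i$ still form a planar Brownian motion. Given its past at time $s_{k-1}$, its position at time $s_k$ has density at most $p^{11}$. The bad positions in any one plane have area at most $Cp^{10}r$. Hence each $s_k$ with $k\ge1$ is bad with conditional probability at most $Cp^{21}r$. The probability that at least $p^2$ of these times are bad is thus at most
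\[
(p^{13}\cdot Cp^{21}r)^{p^2}=(C/p)^{p^2}.
\]
The same bound holds for the final times of the passages.

Take a union bound over $o$ and $i$. Outside an event of probability $e^{-cp^2}$, at most $2p^3$ planes of a sparse offset carry a bad endpoint of some path. Each of the intervals $(0,3/p)$ and $(h-3/p,h)$ contains the heights of more than $2p^3$ of its planes. So we can choose $z^\pm$ among heights that carry no bad endpoint. For a trimmed crossing, $s'$ starts a passage and $t'$ ends one. By (a), every point of $W_l[0,H]$ is within $r/2$ of a sample of $W_l$. This proves (b).
\end{proof}

\subsection{Crossing several boxes}\label{ss:boxes}
\begin{proposition}\label{prop:boxes}
Fix disjoint boxes $R_1,\dots,R_m$, and let $0\le n_k\le p$ be integers. The probability that there is a disjoint family in which, for every $k$, at least $n_k$ paths cross $R_k$ is at most
\[
\exp\Big(-\kappa\sum_{k=1}^m\alpha(R_k)\,n_k^{3/2}+O(p\log p)\Big),
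\]
uniformly in the $n_k$ and in the starting points.
\end{proposition}
\begin{proof}
We may assume that all $n_k\ge1$. Put $n=\sum_kn_k\le mp$. Outside an event of probability $e^{-cp^2}$, every path leaves $F$ before time $H$, and the conclusions of Lemma~\ref{lem:sep} hold for all the boxes. This error is smaller than the claimed bound, so we work outside that event.

\step{Step 1: Extracting blocks.}
Suppose that the family exists. For each $k$, choose a set $J_k$ of $n_k$ paths crossing $R_k$, and one crossing for each of them. Trim these crossings at the heights $z^\pm$ given by Lemma~\ref{lem:sep}. Round their endpoints, by at most $r/4$, to fixed square lattices of mesh $r/4$ in the two planes. Call the rounded points $a_i$ and $b_i$, $i\in J_k$.

Let $R_k'$ be the box between heights $z^-$ and $z^+$ whose cross-section is that of $R_k$, enlarged by $3r$ on every side. Then $\alpha(R'_k)=\alpha(R_k)-O(1/p)$. By Lemma~\ref{lem:sep}(b), the closed balls of radius $2r$ about the rounded points are disjoint, and each path avoids the balls of the others. So these data, with radius $r$ and rate $1/H$, form a block $\bb_k$.

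For each chosen trimmed crossing $[s',t']$, take any
\[
s''\in[s'+\eta/2,s'+\eta],\qquad t''\in[t'-\eta/2,t'].
\]
By Lemma~\ref{lem:sep}(a), the pieces $W_i[s'',t'']$, $i\in J_k$, realize $\bb_k$. Since the boxes are disjoint, the trimmed crossings of one path occupy disjoint time intervals. Hence each piece starts at least $\eta/2$ after the end of the previous piece of the same path, and at least $\eta/2$ after time $0$.

Call the sets $J_k$, the blocks $\bb_k$ and the order of the pieces along each path the \emph{pattern}. There are $e^{O(p\log p)}$ possible patterns.

\step{Step 2: Integrating over times.}
Fix a pattern. Let $Y$ be the Lebesgue measure of the set of all choices of times $(s'',t'')$ in $[0,H]^{2n}$ that have the prescribed order and gaps, and for which the pieces realize every $\bb_k$. If Step 1 produces this pattern, then $Y\ge(\eta/2)^{2n}$.

For fixed times, the starting point of each piece has conditional density at most $\eta^{-3/2}$ given the earlier pieces of its path. So the joint law of the pieces is at most $\eta^{-3n/2}$ times the product measure of Brownian paths with the given durations, started from Lebesgue measure. Under that measure the blocks factorize. Now integrate over the starting times and the durations. On $[0,H]$, Lebesgue measure is at most $eH$ times the exponential law of rate $1/H$. Also, the entrance balls have volume less than one. Therefore
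\[
\Eb[Y]\le\big(eH^2\eta^{-3/2}\big)^n\prod_{k=1}^mq(\bb_k).
\]
By \eqref{eq:kappa}, $q(\bb_k)\le\exp(-\kappa\,\alpha(R_k')n_k^{3/2}+C_0n_k)$. Apply Markov's inequality to $Y$, and sum over the patterns.
\end{proof}

\subsection{The transport estimate}\label{ss:transport}
\begin{proposition}\label{prop:transport}
Let $u\in C^1(\R^3)$, and let $a,b>0$ with $\En_F(u)\le b$. Let $\mathcal A_p$ be the event that there is a disjoint family with
\[
\sum_{i=1}^p\big(u(W_i(0))-u(W_i(t_i))\big)\ge ap.
\]
Then
\[
\limsup_{p\to\infty}p^{-3/2}\log\sup_{\vec x}\Pb_{\vec x}(\mathcal A_p)\le-\kappa\,a^{3/2}b^{-1/2}.
\]
\end{proposition}
\begin{proof}
After changing $a$ and $b$ by arbitrarily small amounts, we may replace $u$ by its piecewise affine interpolant on a fine triangulation of a cube that contains $F$ in its interior. Let $\delta>0$ be small and fixed as $p\to\infty$. The constants $c,C,K$ below do not depend on $\delta$.

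\step{Step 1: A crude bound on the density of paths.}
Tile space by closed cubes $Q$ of side $\delta$, and let $3Q$ be the concentric open cube of side $3\delta$. Given a disjoint family, let $N_Q$ be the number of its paths that meet $Q$ and have diameter more than $6\delta$. Such a path travels between $Q$ and $\partial(3Q)$. It therefore crosses, in one direction or the other, one of the six slabs of size $3\delta\times3\delta\times\delta$ inside $3Q$ that are adjacent to its faces. So some box $R\subset3Q$ with $\alpha(R)=1/3$ is crossed by at least $N_Q/12$ paths.

The cubes fall into $27$ classes, within each of which the sets $3Q$ are disjoint. If $\sum_QN_Q^{3/2}>Kp^{3/2}$, we thus obtain disjoint boxes and crossing numbers with $\sum_k\alpha(R_k)n_k^{3/2}\ge cKp^{3/2}$. The number of choices of boxes and crossing numbers is polynomial in $p$. By Proposition~\ref{prop:boxes}, this event has probability at most $\exp(-(c\kappa K-o(1))p^{3/2})$. Fix $K$ with $cK>a^{3/2}b^{-1/2}$. It now suffices to consider families with
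\begin{equation}\label{eq:crude}
\sum_QN_Q^{3/2}\le Kp^{3/2}.
\end{equation}

\step{Step 2: Tiling the layers.}
The \emph{layers} are the sets $\{k\delta<u<(k+1)\delta\}$, $k\in\Z$. Consider a simplex on which $u$ has gradient $g\ne0$. Tile the layers of the corresponding affine function by boxes of height $\delta/|g|$ and side length $\sqrt\delta/|g|$, with the bottom on the higher level of $u$. Keep the boxes whose closure meets $F$ and lies in the interior of the simplex. Let $\mathcal R$ be the family of all kept boxes. Each of them has $\alpha(R)=\sqrt\delta$ and $\En_R(u)=\delta^2$. They are disjoint and lie in $F^{(C\sqrt\delta)}$, so
\begin{equation}\label{eq:count}
\#\mathcal R\le b_\delta\,\delta^{-2},\qquad\text{where }b_\delta\to b\text{ as }\delta\to0.
\end{equation}
Choose $C_2$ so that all tiles have diameter less than $C_2\sqrt\delta$. Let $Z$ be the union of the sides of the boxes in $\mathcal R$ and the $C_2\sqrt\delta$-neighborhood of the boundaries of the simplices. The sides of one box meet $O(\delta^{-1/2})$ cubes $Q$. Hence $Z$ meets at most $C\delta^{-5/2}$ cubes.

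\step{Step 3: Counting crossings.}
Take a family as in $\mathcal A_p$ that satisfies \eqref{eq:crude}. A path along which $u$ drops by $d$ descends through at least $d/\delta-2$ layers. Paths of diameter at most $6\delta$ have $d\le C\delta$, and we discard them. There remain at least $(a/\delta-C)p$ pairs formed by a path and a layer through which it descends. For each pair, choose a subpath that goes from the upper level to the lower level and stays in the layer in between.

Suppose that this subpath avoids $Z$. Then it stays in one simplex, where $g\neq0$, and every closed tile that it meets has been kept. Since it avoids their sides, it crosses a box of $\mathcal R$ in its layer. On the other hand, a cube $Q$ meets at most $C$ closed layers. By H\"older's inequality and \eqref{eq:crude}, the number of pairs whose subpath meets $Z$ is at most
\[
C\sum_{Q\cap Z\ne\varnothing}N_Q\le C\,(Kp^{3/2})^{2/3}(\delta^{-5/2})^{1/3}\le Cp\,\delta^{-5/6}.
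\]
Let $n_R$ be the number of paths that cross $R$. We have shown that $\sum_{R\in\mathcal R}n_R\ge(a-C\delta^{1/6})p/\delta$. By H\"older's inequality and \eqref{eq:count},
\[
\sum_{R\in\mathcal R}\alpha(R)\,n_R^{3/2}\ge\sqrt\delta\,\frac{(\sum_Rn_R)^{3/2}}{(\#\mathcal R)^{1/2}}\ge(a-C\delta^{1/6})^{3/2}\,b_\delta^{-1/2}\,p^{3/2}.
\]
Apply Proposition~\ref{prop:boxes}, and sum over the polynomially many values of $(n_R)$. Let $p\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
By \eqref{eq:kappa} and Proposition~\ref{prop:pos}, we have $0<\kappa<\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Proposition~\ref{prop:cone} gives the upper bound on $\xi_\Omega(p)$. For the lower bound, let $F$ be the closure of $\mathsf C_\Omega\cap B(0,e)$. Take a smooth function $\psi$ that equals $1$ on $(-\infty,0]$ and satisfies $\psi(1)=0$ and $\int_0^1|\psi'|^3\le1+\eps$. The function $u(x)=\psi(\log|x|)$ has $\En_F(u)\le(1+\eps)|\Omega|$. By \eqref{eq:xi} and Proposition~\ref{prop:transport} with $a=1$,
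\[
\xi_\Omega(p)\ge-\log Q_1\ge\frac{(\kappa-o(1))\,p^{3/2}}{\sqrt{(1+\eps)|\Omega|}}.
\]
Let $p\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
(i) For the upper bound, apply Proposition~\ref{prop:transport} with $F=\ol D$ to the functions $u_n$ of Lemma~\ref{lem:approx}(iii). We may take $a\to1$ and $b\to\CAP$ as $n\to\infty$.

For the lower bound, take $j$ from Lemma~\ref{lem:approx}(ii), and apply Proposition~\ref{prop:low} to $(1+3\eps)j$ with $G=D$. Let $\sigma$ be the divergence of this flow. Choose continuous functions $0\le f^\pm\le1$, compactly supported in $A^\pm$, that equal $1$ on $A^\pm\cap\operatorname{supp}\sigma$. The number of $i$ with $f^+(x_i^+)>0$ and $f^-(x_i^-)>0$ is at least
\[
\sum_i\big(f^+(x_i^+)-(1-f^-(x_i^-))\big)\ge p\,\big(\sigma(A^+)-2\eps-o(1)\big)\ge p
\]
for large $p$. For these indices, $B_i^\pm\subset A^\pm$ when $p$ is large. Keep $p$ of them. The uniform starting points fall into the corresponding balls $B_i^+$ with probability $e^{-O(p\log p)}$. Part (b) of the proposition now gives
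\[
\liminf_{p\to\infty}p^{-3/2}\log\Pb(E_p)\ge-(\kappa+\eps)(1+3\eps)^{3/2}(\CAP^{-1/2}+\eps).
\]
Let $\eps\to0$.

(ii) Let $X_p$ and $\Lambda$ be the left and right sides of \eqref{eq:flux}. Fix $\gamma>0$ and a small $s>0$. On $E_p\cap\{X_p\ge\Lambda+\gamma\}$, the average drop of $u_n+s\phi$ along the paths is at least $1+s(\Lambda+\gamma)-o_n(1)$. Moreover,
\[
\lim_{n\to\infty}\En_D(u_n+s\phi)=\En_D(u_*+s\phi)=\CAP\cdot\big(1+3s\Lambda+O(s^2)\big).
\]
Proposition~\ref{prop:transport}, followed by $n\to\infty$, gives
\begin{align*}
\limsup_{p\to\infty}p^{-3/2}\log\Pb(E_p,\ X_p\ge\Lambda+\gamma)
&\le-\frac{\kappa}{\sqrt{\CAP}}\cdot\frac{(1+s(\Lambda+\gamma))^{3/2}}{(1+3s\Lambda+O(s^2))^{1/2}}\\
&=-\frac{\kappa}{\sqrt{\CAP}}\Big(1+\frac32s\gamma+O(s^2)\Big).
\end{align*}
For small $s$ this is strictly less than the limit in (i). Hence $\Pb(X_p\ge\Lambda+\gamma\mid E_p)\to0$. The same argument for $-\phi$ completes the proof.
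\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
Let $\mathcal C$ be closed, and let $a>0$ satisfy $a^{3/2}<\inf_{\mathcal C}I$. (If there is no such $a$, the upper bound is trivial.) By \eqref{eq:dual} and compactness, $\mathcal C$ is covered by finitely many sets $\{\sigma:\int u\,d\sigma>a\}$ with $u\in C^1(\R^3)$ and $\En_D(u)\le1$. Proposition~\ref{prop:transport} applies to each of them with $F=\ol D$ and $b=1$. This gives the upper bound.

For the lower bound, by Lemma~\ref{lem:approx}(i) it suffices to consider $\sigma=\dv j\in\mathcal O$, where $j$ is a polyhedral flow with compact support in $D$, and to obtain the rate $\kappa\int|j|^{3/2}$. Apply Proposition~\ref{prop:low} with a set $G$ such that $\ol G\subset D$. Since $\sigma^\pm$ have mass at most one, we have $n\le(1+2\eps)p$ for large $p$. If $n>p$, discard $n-p$ of the pairs of balls. If $n<p$, require the $p-n$ additional paths to stay in disjoint balls of radius $1/p$ in $D\setminus\ol G$. This requirement, and the condition that the other paths start in the balls $B_i^+$, cost a factor $e^{-O(p\log p)}$.

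Fix finitely many continuous functions $f$ with $|f|\le1$. For large $p$, on the resulting event, $G_p$ holds and $|\int f\,d\sigma_p-\int f\,d\sigma|\le7\eps$ for each of them. Thus $\sigma_p\in\mathcal O$ if $\eps$ is small and $p$ is large. The event has probability at least $\exp(-(\kappa+\eps)p^{3/2}\int|j|^{3/2}-O(p\log p))$. Let $p\to\infty$ and then $\eps\to0$.
\end{proof}

\appendix
\section{Approximation of flows and potentials}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:approx}]
We first approximate a field $j\in C_c^\infty(D;\R^3)$ by polyhedral flows, using a variant of the Raviart--Thomas interpolation \cite{RT}. Take the standard triangulation of the cubic lattice of mesh $s$, and mark one face $F_T$ of each tetrahedron $T$. Let $j_T$ be the constant vector that has the same fluxes as $j$ through the other three faces. Then $|j_T-j|\le Cs$ on $T$, and $j_T=0$ if $T$ misses the support of $j$. Put $m_T=\int_T\dv j$. By the divergence theorem, the outward flux of $j_T$ through $F_T$ is that of $j$ minus $m_T$. Hence the resulting polyhedral flow has divergence $\sum_Tm_T\nu_T$, where $\nu_T$ is the uniform probability measure on $F_T$. This measure converges weakly to $\dv j$ as $s\to0$. Its total variation is at most $\int|\dv j|$, and it is supported within distance $2s$ of the support of $\dv j$. So it suffices to prove (i) and (ii) with smooth fields in place of polyhedral flows.

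(i) Take $j$ nearly optimal in \eqref{eq:I}. Since $D$ is Lipschitz, patching local inward directions gives a smooth compactly supported field $v$ such that $\Psi_t=\mathrm{id}+tv$ maps $\ol D$ into $D$ for small $t>0$. The field
\[
\Big(\frac{(D\Psi_t)\,j}{\det D\Psi_t}\Big)\circ\Psi_t^{-1}
\]
has compact support in $D$, and its divergence is the image of $\sigma$ under $\Psi_t$. As $t\to0$, this divergence tends to $\sigma$, and the $L^{3/2}$ norm tends to that of $j$. Now mollify. Neither operation increases the total variation of the divergence.

(ii) Let $\mathcal V$ be the space of $j\in C_c^\infty(D;\R^3)$ whose divergence has compact support in $A^+\cup A^-$. Put $L(j)=\int_{A^+}\dv j=-\int\nabla u_*\cdot j$, and let $\|L\|$ be its norm on $\mathcal V\subset L^{3/2}$. By the Hahn--Banach theorem, $L(j)=-\int g\cdot j$ on $\mathcal V$ for some $g$ with $\|g\|_{L^3(D)}=\|L\|$. The field $g$ annihilates all divergence-free test fields. By de Rham's theorem, $g=\nabla u$ for some $u\in W^{1,3}_{\rm loc}(D)$.

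Since $D$ is connected, every $f\in C_c^\infty(A^+\cup A^-)$ of mean zero is the divergence of a test field in $D$. For such $f$ we get $\int uf=\int_{A^+}f$. So, after adding a constant, $u=1$ on $A^+$ and $u=0$ on $A^-$. Truncating $u$ to $[0,1]$ gives a competitor in \eqref{eq:cap}, whence $\|L\|^3\ge\CAP$. Thus there is $j\in\mathcal V$ with $L(j)=1$ and $\int|j|^{3/2}<\CAP^{-1/2}+\eps$.

(iii) Extend $u_*$ to a function in $W^{1,3}(\R^3)$, and let $u_n$ be its mollification at scale $s=1/n$. For $x\in A^+$, the function $u_*-1$ vanishes on a fixed fraction of $B(x,s)$. By the Poincar\'e and H\"older inequalities,
\[
|u_n(x)-1|\le Cs^{-3}\int_{B(x,s)}|u_*-1|\le Cs^{-2}\int_{B(x,s)}|\nabla u_*|\le C\|\nabla u_*\|_{L^3(B(x,s))}.
\]
The right side tends to zero uniformly in $x$. The same argument applies on $A^-$, and the bounds extend to the closures by continuity of $u_n$.
\end{proof}

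\end{document}
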